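\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[authoryear,round]{natbib}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Communication for Federated Variational Inequalities\\ with Unlimited Local Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much heterogeneous workers must communicate to solve a monotone variational inequality (VI) when each worker knows its own operator completely, computes without limit, and encodes its messages in any way.
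Let the local operators on $\R^d$ be $\mu$-strongly monotone and $\delta$-similar. Put $\chi=\delta/\mu$ for VIs and saddle problems, and $\chi=\sqrt{\delta/\mu}$ for convex minimization.
We prove that every randomized protocol exchanges $\Omega(d\chi/\log\chi)$ bits to reach a constant relative accuracy, however many rounds it uses.
We also prove that accuracy $\eps$ requires $\Omega(\chi\log(1/\eps))$ rounds, even with a budget of $d^2/\mathrm{poly}(\chi/\eps)$ bits.
Both bounds hold for two workers with affine operators, in every dimension $d\ge C(\chi/\eps)^8$.
For a fixed number of workers, rounded versions of standard methods attain them up to logarithmic factors on nonlinear problems.
To our knowledge, lower bounds that grow polynomially with $\chi$ were previously known only in oracle models or under span assumptions.
As a consequence, streaming algorithms for least squares with condition number $\kappa$ and $d^2/\mathrm{poly}(\kappa)$ bits of memory need $\Omega(\sqrt\kappa)$ passes.
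\end{abstract}

\section{Introduction}

In a federated VI, $m$ workers hold operators $F_1,\dots,F_m$ and look for a root of their mean. Convex minimization and convex--concave saddle problems are the main examples. Local steps and compression are used because computing is cheap and communicating is expensive. The basic question is how much communication remains once these tools are pushed to their limit.

Existing lower bounds answer this question by restricting the workers. In the intermittent-communication model, a worker makes $K$ oracle calls per round and may send messages of any length \citep{woodworth2021}. \citet{novoselov2026} determine the rates for VIs with identical workers in this model, and list heterogeneous workers as an open problem. Their hard dimension grows with $K$, so that no worker can read its whole operator. Lower bounds for heterogeneous workers typically confine the iterates to spans of previously computed vectors \citep{arjevani2015,beznosikov2021,patel2024}.

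Neither restriction describes a worker that stores its data and may run any program on it. Such a worker could send sketches, curvature information, or codes that are useful only when combined with later messages. For this model, the lower bound $\Omega(d\log(1/\eps))$ bits goes back to \citet{tsitsiklis1987}. It does not grow with the condition number, whereas the cost of gradient methods does. We show that the polynomial dependence of the best gradient methods on the condition number cannot be improved by any protocol.

\paragraph{The certificate barrier.}
The solution and the values of the local operators at it take $\widetilde O(d)$ bits per worker, and each worker can check its part alone. Thus the problem has short certificates. An argument that uses only the product structure of the final transcript cannot prove a larger bound, and the proof must follow the protocol in time.

Our instance has the solution $\sum_jq^jU^jx_0$, where $U$ alternates between two Haar matrices held by different workers. We show that one round advances the workers by one term of this series. We also show that $d/C$ bits, exchanged in any order, advance them by logarithmically many terms. The main difficulty is that bits sent long ago might become useful later. We remove them by publishing in advance the action of each matrix on the directions that those bits describe.

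\paragraph{Contributions.}
\begin{itemize}[leftmargin=*,nosep]
\item \emph{Bits.} For a fixed number of workers, the communication complexity in high dimension is $\widetilde\Theta(d\,\delta/\mu)$ for VIs and saddle problems and $\widetilde\Theta(d\sqrt{\delta/\mu})$ for minimization.
\item \emph{Rounds.} The known span lower bounds on the number of rounds hold for all protocols that send up to $d^2/\mathrm{poly}(\chi/\eps)$ bits. With $\widetilde O(d^2)$ bits each, workers can send their affine operators in one round.
\item \emph{Consequences.} We obtain gap lower bounds for heterogeneous workers that hold for every number of local steps, and a pass lower bound for streaming least squares.
\end{itemize}

\begin{table}[t]
\centering\small
\caption{Lower Bounds on Rounds $N$ and Bits $B$ for a Fixed Number of Workers}
\label{tab:results}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{PROBLEM}&\textbf{ALGORITHMS}&\textbf{SOURCE}&\textbf{BOUND}\\
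\midrule
Minimization&Span&\citet{arjevani2015}&$N=\Omega(\chi\log\frac1\eps)$\\
Saddle&Span&\citet{beznosikov2021}&$N=\Omega(\chi\log\frac1\eps)$\\
Both&All with $B\le cd^2(\eps/\chi)^6$&\textbf{Thm.~\ref{thm:rounds}}&$N=\Omega(\chi\log\frac1\eps)$\\
\midrule
Minimization&All&\citet{tsitsiklis1987}&$B=\Omega(d\log\frac1\eps)$\\
Both&All&\textbf{Thm.~\ref{thm:bits}}&$B=\Omega\bigl(d\chi\frac{\log(1/\eps)}{\log(\chi/\eps)}\bigr)$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Comparison with prior work.}
Table~\ref{tab:results} lists the closest bounds. Without a span assumption, \citet{arjevani2015} treat a single round, and \citet{dagan2019} prove quadratic memory bounds for a single pass. \citet{korhonen2021} obtain bit lower bounds that grow linearly with the number of workers, but have no polynomial factor in the condition number. The bounds of \citet{vempala2020} and \citet{ghadiri2024} for regression and linear programming are expressed through the bit length of the input. Our hard instances need only constant accuracy, and their condition number can be a small power of the dimension.

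\paragraph{Related work.}
Methods that use similarity to save rounds were developed by \citet{beznosikov2021} and \citet{kovalev2022}, and combined with compression by \citet{beznosikov2023}. Recent work analyzes Local SGD \citep{patel2026} and SCAFFOLD \citep{tovmasyan2026} under similarity. \citet{he2023} prove lower bounds for span algorithms that use unbiased compressors.

Our proof borrows four ideas. Splitting a chain between two workers is due to \citet{arjevani2015}. The round argument is a continuous version of pointer chasing \citep{nisan1993}. Publishing the parts of an input about which too much is known comes from presampling \citep{unruh2007} and lifting theorems \citep{goos2017}. Recursions for the overlap with a hidden vector appear in matrix--vector query bounds \citep{simchowitz2018}. In our setting a short message can describe any direction in part, so the next pointer is never close to uniform. We replace closeness in distribution by a bound on the pointer's energy in low-dimensional subspaces.

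\paragraph{Organization.}
Section~\ref{sec:model} defines the model. Section~\ref{sec:affine} states the lower bounds and Section~\ref{sec:nonlinear} the matching upper bounds. All proofs are in the supplement.

\section{Model and assumptions}\label{sec:model}

\paragraph{Notation.}
Vector norms are Euclidean, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms, and $P_W$ is the orthogonal projector onto a subspace $W$. Logarithms are natural unless a base is shown. The letters $C$ and $c$ denote large and small universal constants.

\begin{assumption}[Similar local operators]\label{ass:main}
Let $0<\mu\le\delta\le L/2$ and $R_0>0$, and write $F=\frac1m\sum_iF_i$. For every $i$, the map $F_i:\R^d\to\R^d$ is $\mu$-strongly monotone and $L$-Lipschitz, the difference $F_i-F$ is $\delta$-Lipschitz, and $\|F_i(z_0)\|\le LR_0$. The root $z_\star$ of $F$ satisfies $\|z_\star-z_0\|\le R_0$.
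\end{assumption}

The \emph{VI class} contains all such instances, and for it $\chi=\delta/\mu$. The \emph{minimization class} contains those with $F_i=\nabla f_i$, and for it $\chi=\sqrt{\delta/\mu}$. The choice $\delta=L/2$ corresponds, up to constants, to making no similarity assumption.

\begin{definition}[Protocol]\label{def:protocol}
Worker $i$ knows $F_i$ and the parameters. In every round, each worker broadcasts a bit string that depends on its operator, on the earlier rounds, and on shared or private randomness. The string belongs to a prefix-free set determined by the earlier rounds and the shared randomness. A designated worker then outputs $\widehat z$. All maps are Borel and otherwise arbitrary. The protocol has budget $(N,B)$ if every execution has at most $N$ rounds and at most $B$ bits in total.
\end{definition}

A worker that knows $F_i$ can simulate any number of exact or stochastic oracle calls, and broadcasts can simulate a server. The model therefore contains all local-step and compressed methods that use finite precision.

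\section{Affine VI}\label{sec:affine}

In both theorems below, the hard instances of the VI class are quadratic saddle problems, and those of the minimization class are convex quadratics. They have Lipschitz constant at most $2\delta$ and are drawn from a distribution that does not depend on the protocol.

\begin{theorem}[Bits]\label{thm:bits}
Consider either class, and let $m\ge2$, $\chi\ge C$, $0<\eps\le10^{-4}$ and $d\ge C(\chi/\eps)^8$. Every protocol with any number of rounds and
\[
B\le c\,d\chi\,\frac{\log(1/\eps)}{\log(\chi/\eps)}
\]
has an instance on which $\|\widehat z-z_\star\|>\eps R_0$ with probability at least $0.97$.
\end{theorem}

\begin{theorem}[Rounds]\label{thm:rounds}
Under the same conditions, the same conclusion holds for every protocol with
\[
N\le c\,\chi\log(1/\eps)\qquad\text{and}\qquad B\le c\,d^2(\eps/\chi)^6 .
\]
\end{theorem}

Choosing $\mu$ according to the budget gives bounds for monotone and convex problems. We use the Minty gap $\mathrm{Gap}(z)=\sup_{\|u-z_\star\|\le R_0}\langle F(u),z-u\rangle$.

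\begin{corollary}[Gap bounds for any number of local steps]\label{cor:gap}
Let $m\ge2$, $T\ge1$ and $d\ge CT^8$. Suppose that either $N\le T$ and $B\le cd^2/T^6$, or $B\le dT/\log(2T)$. Then the protocol has a $\delta$-similar affine monotone instance with $\E\,\mathrm{Gap}(\widehat z)\ge c\,\delta R_0^2/T$. It also has a $\delta$-similar convex quadratic instance whose mean $f$ satisfies $\E f(\widehat z)-\min f\ge c\,\delta R_0^2/T^2$.
\end{corollary}

\begin{corollary}[Streaming least squares]\label{cor:stream}
Let $\chi\ge C$, $0<\eps\le10^{-4}$ and $d\ge C(\chi/\eps)^8$. A randomized algorithm reads the rows of a $d\times d$ system $Ax=y$ in a fixed order and keeps at most $cd^2(\eps/\chi)^7$ bits between rows. Suppose that it finds $A^{-1}y$ to relative error $\eps$ with probability at least $1/2$ whenever $A^\top A$ has condition number at most $\chi^2$. Then it makes at least $c\chi\log(1/\eps)$ passes.
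\end{corollary}

\section{Nonlinear monotone VI}\label{sec:nonlinear}

The upper bounds come from known iterations with rounded messages. Put $\Lambda=\log(L/(\mu\eps))$.

\begin{theorem}[Rounded first-order methods]\label{thm:upper}
Let $0<\eps\le1/2$. In every dimension, a deterministic protocol attains $\|\widehat z-z_\star\|\le\eps R_0$ with
\begin{enumerate}[label=(\roman*),nosep]
\item $N=O(\chi\log(1/\eps))$ and $B=O(md\chi\Lambda^2)$ on the VI class;
\item $N=O(\chi\Lambda^2)$ and $B=O(md\chi\Lambda^3)$ on the minimization class.
\end{enumerate}
\end{theorem}

\begin{corollary}[Communication complexity]
Fix $m\ge2$ and assume the conditions of Theorem~\ref{thm:bits}. The least number of bits that guarantees $\|\widehat z-z_\star\|\le\eps R_0$ with probability $1/2$ is
\[
\widetilde\Theta\bigl(d\,\delta/\mu\bigr)\ \text{ for VIs and saddle problems},\qquad
\widetilde\Theta\bigl(d\sqrt{\delta/\mu}\bigr)\ \text{ for minimization},
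\]
where the tilde hides powers of $\Lambda$. The rate is the same for affine and for nonlinear operators.
\end{corollary}

For VIs, the numbers of rounds in Theorems~\ref{thm:rounds} and~\ref{thm:upper} agree up to a constant factor.

\section{Discussion and Conclusion}

With a fixed number of workers and in high dimension, neither local computation nor coding improves on rounded first-order methods by more than logarithmic factors. This holds for bits and for rounds.Three questions are not settled here. The bounds on bits differ by logarithmic factors. The lower bounds require $\chi\le c\,\eps d^{1/8}$, and we do not know whether $\widetilde\Omega(d\chi)$ persists up to $\chi\approx d$. Finally, the lower bounds count the bits that cross one cut between the workers, so they do not determine the dependence on $m$.

\appendix
\section*{Supplementary Material}

\section{Posteriors of two Haar matrices}\label{app:posterior}

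This appendix describes what is known about two random matrices after some public announcements. Let $r\ge8$, let $Q_1,Q_2$ be independent and Haar distributed on $SO(r)$, and let \emph{player} $i$ hold $Q_i$.

A \emph{process} is a sequence of boundedly many public moves, and the \emph{history} is the record of the moves made so far. Each move is chosen as a Borel function of the history and has one of three types.
\begin{itemize}[leftmargin=*,nosep]
\item A \emph{coin} is an independent uniform random variable.
\item A \emph{message} of player $i$ announces which cell of a finite partition of $SO(r)$ contains $Q_i$.
\item A \emph{query} to player $i$ announces the restriction $Q_i|_V$ to a subspace $V$.
\end{itemize}
The bits of a deterministic protocol are messages with two cells. All other moves serve only the analysis. Messages of player $i$ and queries to player $i$ are called its moves.

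Let $H_i$ be the sum of the subspaces queried to player $i$, and let $S_i$ be the intersection of the cells it has announced. Let $\gamma_i$ be the uniform law on the matrices of $SO(r)$ that agree with $Q_i$ on $H_i$. The \emph{deficiency} of player $i$ is
\[
\Delta_i=-\log\gamma_i(S_i)\ge0 .
\]
These objects change only at the moves of player $i$.

\begin{lemma}[Posteriors]\label{lem:posterior}
Given the history, $Q_1$ and $Q_2$ are independent and $Q_i$ has law $\gamma_i(\cdot\mid S_i)$. Let $\Delta_i'$ be the deficiency after one more move of player $i$.
\begin{enumerate}[label=(\roman*),nosep]
\item For a query, the conditional law of the answer has density $e^{\Delta_i-\Delta_i'}$ with respect to its law under $\gamma_i$. Hence $\E[e^{\Delta_i'}\mid\text{history}]\le e^{\Delta_i}$.
\item For a message, the announced cell has conditional probability $e^{\Delta_i-\Delta_i'}$. Hence one bit gives $\E[e^{\Delta_i'}\mid\text{history}]\le2e^{\Delta_i}$.
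\end{enumerate}
In particular, a query does not increase $\E\Delta_i$, and a bit increases it by at most one.
\end{lemma}
\begin{proof}
We use induction on the moves. A move of player $i$ reveals a function of $Q_i$ and the history, so conditional independence is preserved. For a query, disintegrate $\gamma_i=\int\gamma_i^a\,\nu(da)$ over the answers $a$. Under $\gamma_i(\cdot\mid S_i)$ the answer has law $\gamma_i^a(S_i)\nu(da)/\gamma_i(S_i)$, and given $a$ the matrix has law $\gamma_i^a(\cdot\mid S_i)$. For a message, a cell $A$ has probability $\gamma_i(S_i\cap A)/\gamma_i(S_i)$. The last claim is Jensen's inequality.
\end{proof}

The next lemma bounds how well the image of a random vector can be predicted. The bound is small when the vector is spread out or the matrix is little known on its support.

\begin{lemma}[One multiplication]\label{lem:link}
Fix a history and a subspace $V\subseteq H_i^\perp$, and take all expectations conditionally on the history. Let a vector $p\in V$ and a subspace $W$ be random and jointly independent of $Q_i$, with $\|p\|\le1$ and $\|\E pp^\top\|_{\rm op}\le\lambda$. Let $\Delta_i^V$ be the deficiency that a query on $V$ would leave. For every $h\ge0$,
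\[
\E\bigl[\|P_WQ_ip\|^2\,\mathbf 1\{\Delta_i^V\ge\Delta_i-h\}\bigr]
\le\frac{200}r\bigl(\E\dim W+\dim H_i+\lambda(h+1)\bigr).
\]
For $h=\Delta_i$ the indicator equals one.
\end{lemma}
\begin{proof}
We may assume $\lambda>0$ and $\dim H_i\le r/2$, since otherwise the claim is trivial. Define $\psi(Q)=(\E_{p,W}\|P_WQp\|^2)^{1/2}$. This function depends only on $Q|_V$, and
\[
|\psi(Q)-\psi(Q')|\le\bigl(\E\|(Q-Q')p\|^2\bigr)^{1/2}\le\sqrt\lambda\,\|Q-Q'\|_F .
\]
Under $\gamma_i$ we have $Q=Q_0R$, where $Q_0$ is fixed and $R$ is Haar on $SO(H_i^\perp)$. Thus $Qp$ is uniform on a sphere of radius at most one in a space of dimension $r'\ge r/2$. The mean of $\psi$ under $\gamma_i$ is therefore at most $a=(2\E\dim W/r)^{1/2}$.

A $1$-Lipschitz function on $SO(r')$ exceeds its mean by $t$ with probability at most $e^{-(r'-2)t^2/24}$ \citep[Theorem~5.17]{meckes2019}. Since $r'-2\ge r/4$,
\[
\gamma_i\bigl\{(\psi-a)_+^2>s\bigr\}\le e^{-rs/(96\lambda)} .
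\]
The event $\mathcal G=\{\Delta_i^V\ge\Delta_i-h\}$ depends only on $Q_i|_V$. On this event the law of $Q_i|_V$ has density at most $e^h$, by Lemma~\ref{lem:posterior}(i). Hence
\[
\E\bigl[(\psi-a)_+^2\mathbf 1_{\mathcal G}\bigr]
\le\int_0^\infty\min\{1,e^{h-rs/(96\lambda)}\}\,ds=\frac{96\lambda(h+1)}r .
\]
By independence, the left side of the claim is $\E[\psi^2\mathbf 1_{\mathcal G}]$. It remains to use $\psi^2\le2a^2+2(\psi-a)_+^2$.
\end{proof}

The last lemma of this appendix disposes of old bits. After the extension it provides, a few further queries are unlikely to uncover much accumulated deficiency.

\begin{lemma}[Stabilization]\label{lem:stable}
Let $b\ge4$, $k\ge1$, $\eta>0$ and $\theta=b/(4k)$. Every process with $\E\Delta_i<\infty$ can be extended by coins and moves of player $i$ so that the following holds.
\begin{enumerate}[label=(\roman*),nosep]
\item The extension increases $\Psi_i=\E[\Delta_i+\theta\dim H_i]$ by at most $\eta$.
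\item Let $\Delta_i^0$ be the deficiency after the extension. For every continuation, by both players, that increases $\dim H_i$ by at most $2k$, the final deficiency is at most $\Delta_i^0-b$ with probability at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among all extensions by coins and moves of player $i$, choose one whose value of $\Psi_i$ is within $\eta$ of the infimum. The infimum is finite and nonnegative. Comparison with the empty extension proves (i).

\emph{Simulating a continuation.} Fix a continuation as in (ii). Use a coin to draw a copy of the other player's matrix from its conditional law, and draw all coins of the continuation in advance. Consider the simulation of the continuation in which this copy replaces the other player's matrix. Its only real moves are those of player $i$. By conditional independence, it has the same joint law with $Q_i$ as the true continuation.

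Given the history and these coins, let $A$ be the set of values of $Q_i$ for which the simulation ends with deficiency at most $\Delta_i^0-b$. Let $\pi$ be the conditional probability of $A$. We must show that $\E\pi\le\eta$.

\emph{A competing extension.} Let player $i$ announce whether $Q_i\in A$. If the answer is no, stop. The deficiency has then increased by $-\log(1-\pi)$. If the answer is yes, run the simulation. Membership in $A$ is determined by the announcements made in the simulation, so the first message does not affect the final deficiency, which is at most $\Delta_i^0-b$. The conditional expectation of $\Delta_i+\theta\dim H_i$ thus changes by at most
\[
-(1-\pi)\log(1-\pi)+\pi(-b+2k\theta)\le\pi(1-b/2)\le-\pi .
\]
This is again an extension by coins and moves of player $i$. Near-minimality gives $\E\pi\le\eta$.
\end{proof}

\section{Following the chain}\label{app:chain}

We now follow a chain of alternating products, discarding a small part of each vector. Fix an integer $k\ge1$ and a public unit vector $p_0\in\R^r$. Let $i(j)=1$ for odd $j$ and $i(j)=2$ for even $j$.

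When $p_{j-1}$ is public, the $j$th \emph{pointer} is $y_j=Q_{i(j)}p_{j-1}$, and player $i(j)$ is its \emph{owner}. For a positive semidefinite matrix $\Sigma$ of trace at most one, let $V(\Sigma)$ be the span of its eigenvectors with eigenvalue above $1/k$. This subspace has dimension less than $k$.

\begin{definition}[Step]
\emph{Step $j$} chooses a public subspace $T_j\supseteq H_{i(j+1)}$, queries the owner on $\operatorname{span}\{p_{j-1}\}$, and sets
\[
e_j=P_{T_j}y_j,\qquad p_j=y_j-e_j .
\]
The step is \emph{ordinary} if $T_j=H_{i(j+1)}+V\bigl(\E[y_jy_j^\top\mid\text{history}]\bigr)$. In an ordinary step, the owner may send messages between the choice of $T_j$ and the query.
\end{definition}

The space $H_{i(j+1)}$ contains $p_{j-2},p_{j-4},\dots$, so the vectors $p_j$ with indices of equal parity are orthogonal. Also $\|p_j\|^2=1-\sum_{l\le j}\|e_l\|^2$.

\begin{definition}[Hidden pointer]
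At a given stage of a process, $y_j$ is \emph{$\alpha$-hidden} if
\[
\E\|P_Wy_j\|^2\le\frac{800}r\,\E\dim W+\alpha
\]
for every subspace $W$ that is a function of the history, the non-owner's matrix, and further coins.
\end{definition}

Coins and moves of the non-owner preserve this property, because they reveal only functions of the same data. The first pointer is initially $0$-hidden, since it is uniform on the sphere.

In the rest of this appendix, $\overline H\ge1$ and $\overline\Delta$ are upper bounds on $\E\dim H_i$ and $\E\Delta_i$ whenever a subspace $T_j$ is chosen or a step is made. Put
\[
\beta_0=\frac{800}r\Bigl(\overline H+\frac{\overline\Delta+1}k\Bigr).
\]

\begin{lemma}[Ordinary step]\label{lem:step}
After an ordinary step $j$, the pointer $y_{j+1}$ is $\beta_0$-hidden. If $y_j$ was $\alpha$-hidden when $T_j$ was chosen, then
\begin{equation}\label{eq:loss}
\E\|e_j\|^2\le\frac{800}r(\overline H+k)+\alpha .
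\end{equation}
\end{lemma}
\begin{proof}
Inequality~\eqref{eq:loss} is the definition with $W=T_j$. For the first claim, condition on the history at the moment when $T_j$ is chosen. The vector $p_j$ and everything announced during the step are functions of $Q_{i(j)}$. Hence $p_j$ and any admissible $W$ are jointly independent of $Q_{i(j+1)}$. By the choice of $T_j$, the vector $p_j$ is orthogonal to $H_{i(j+1)}$ and $\|\E p_jp_j^\top\|_{\rm op}\le1/k$. Apply Lemma~\ref{lem:link} with $V=H_{i(j+1)}^\perp$ and $h=\Delta_{i(j+1)}$, and take expectations.
\end{proof}

Lemma~\ref{lem:step} is enough for the bound on rounds. For the bound on bits, both players must be allowed to speak many times between two steps.

\begin{definition}[Phase]
Let $b=\lfloor r/10^4\rfloor\ge4$, $1\le\ell\le k$ and $\eta>0$. A \emph{phase} that starts with the pointer $y_s$ has four parts.
\begin{enumerate}[label=(\arabic*),nosep]
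\item Stabilize the non-owner of $y_s$ by Lemma~\ref{lem:stable}, and make the ordinary step $s$.
\item Stabilize the non-owner of $y_{s+1}$.
\item Run the next $b$ bits of the protocol, or all remaining bits if there are fewer.
\item Make steps $s+1,\dots,s+\ell$ with the subspaces $T_j$ of the \emph{silent process}. This is the process that omits part (3) and makes $\ell$ ordinary steps after part (2).
\end{enumerate}
\end{definition}

In part (4), each $T_j$ is a function of the history after part (2) and of the pointers already revealed, so it is public. Part (3) makes no queries. Hence the real and the silent process have the same spaces $H_i$ and the same vectors $p_j$ and $e_j$. We take $\overline H$ and $\overline\Delta$ to be valid for both processes.

\begin{lemma}[One phase]\label{lem:phase}
Let $\beta=\beta_0+2\eta+2e^{-b}$ and $\alpha=4^{-\ell}+2\beta$. If the current pointer is $\alpha$-hidden at the start of a phase, then the current pointer at its end is $\alpha$-hidden, and every step of the phase satisfies~\eqref{eq:loss}.
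\end{lemma}
\begin{proof}
\emph{The losses.} Both stabilizations act on the current non-owner, so they keep the current pointer hidden. Lemma~\ref{lem:step} gives~\eqref{eq:loss} for step $s$ and, by induction, for the $\ell$ steps of the silent process. The real process has the same vectors $e_j$.

\emph{Splitting a pointer.} From now on consider the real process. Fix $j\in\{s+1,\dots,s+\ell\}$ and put $i=i(j+1)$. Given the history just before step $j$, define
\[
\Sigma_j=\E[p_jp_j^\top\mid\text{history}],\qquad\lambda_j=\|\Sigma_j\|_{\rm op}\le1,\qquad V=V(\Sigma_j)\subseteq H_i^\perp .
\]
Let $\mathcal G=\{\Delta_i^V\ge\Delta_i-3b\}$, and let $\Delta_i^0$ be the deficiency of player $i$ right after its stabilization in this phase.

Since then, player $i$ has sent at most $b$ bits and has answered only queries otherwise. Lemma~\ref{lem:posterior} gives $\E e^{\Delta_i-\Delta_i^0}\le2^b$, so $\Prob\{\Delta_i>\Delta_i^0+2b\}\le e^{-b}$. Next consider the continuation that runs up to the present moment and then queries $V$. It increases $\dim H_i$ by at most $\ell+k\le2k$. Lemma~\ref{lem:stable}(ii) gives $\Prob\{\Delta_i^V\le\Delta_i^0-b\}\le\eta$. Therefore
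\[
\Prob(\mathcal G^c)\le\eta+e^{-b}.
\]

Let $W$ be a function of the history after step $j$, of $Q_{i(j)}$, and of coins. Given the history before step $j$, the pair $(p_j,W)$ is independent of $Q_i$. We have
\[
\|P_Wy_{j+1}\|^2\le2\|P_WQ_iP_Vp_j\|^2+2\|P_WQ_i(I-P_V)p_j\|^2 .
\]
On $\mathcal G$, bound the first norm by Lemma~\ref{lem:link} with $\lambda=\lambda_j$ and $h=3b$. Outside $\mathcal G$, bound it by one. For the second norm, use Lemma~\ref{lem:link} with the subspace $H_i^\perp$, $\lambda=1/k$ and $h=\Delta_i$. Since $400(3b+1)/r\le1/4$, we obtain
\begin{equation}\label{eq:contract}
\E\|P_Wy_{j+1}\|^2\le\frac{800}r\,\E\dim W+\frac14\E\lambda_j+\beta .
\end{equation}

\emph{Contraction.} For $j<s+\ell$, let $w$ be a top unit eigenvector of $\Sigma_{j+1}$ and let $W$ be the span of $(I-P_{T_{j+1}})w$. This subspace is a function of the history after step $j$, and
\[
\E\lambda_{j+1}=\E\langle w,p_{j+1}\rangle^2\le\E\|P_Wy_{j+1}\|^2\le\tfrac14\E\lambda_j+2\beta .
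\]
Here we used $800/r\le\beta$. Hence $\E\lambda_{s+\ell}\le4^{1-\ell}+\frac83\beta$. Inequality~\eqref{eq:contract} with $j=s+\ell$ now shows that $y_{s+\ell+1}$ is $\alpha$-hidden.
\end{proof}

\section{A hard linear system}\label{app:system}

On $\R^r\times\R^r$ define
\[
U_1(u,v)=(0,Q_1u),\qquad U_2(u,v)=(Q_2v,0),\qquad U=U_1+U_2 .
\]
The matrix $U$ is orthogonal. For $n\ge2$ let
\begin{equation}\label{eq:system}
q=1-\frac1n,\qquad x_0=(p_0,0),\qquad x_\star=(I-qU)^{-1}x_0 .
\end{equation}

\begin{proposition}\label{prop:core}
Let $n\ge C$, $0<\eps\le10^{-4}$, $M=n/\eps$ and $r\ge CM^8$. Consider a deterministic two-player protocol with budget $(N,B)$, whose output $\widehat x$ is a function of the transcript and of one designated player's matrix. Suppose that
\begin{enumerate}[label=(\alph*),nosep]
\item $N\le\frac n8\log(1/\eps)$ and $B\le cr^2/M^6$, or
\item $B\le c\,rn\log(1/\eps)/\log M$.
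\end{enumerate}
Then, with probability at least $0.97$,
\[
\|x_\star\|\le2\sqrt n\qquad\text{and}\qquad\|\widehat x-x_\star\|>4\eps\sqrt n .
\]
\end{proposition}
\begin{proof}
Put $J=\lceil n\log M\rceil\le M^2$ and $\omega=M^{-3/2}/100$. In each case we build a process with $J$ steps and with the following properties, for some integer $J_0\le\frac n8\log(1/\eps)$.
\begin{enumerate}[label=(P\arabic*),nosep]
\item The whole protocol has been run before $T_{J_0+1}$ is chosen.
\item $\E\|e_j\|^2\le\omega^2$ for all $j\le J$.
\item For $J_0<j\le J$, the pointer $y_j$ is $\alpha$-hidden when $T_j$ is chosen, and $800/r+\alpha\le\omega^2$.
\end{enumerate}

\emph{Case (a).} Take $J_0=N$ and $k=\lceil\sqrt{B+1}\rceil$. The two messages of a round do not depend on each other, so we may announce them in either order. In round $j$, the non-owner of $y_j$ speaks first. Then we make the ordinary step $j$, during which the owner sends its message. After the last round we continue with ordinary steps.

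By Lemma~\ref{lem:posterior} we may take $\overline H=J$ and $\overline\Delta=B$. By Lemma~\ref{lem:step}, every pointer is $\beta_0$-hidden when its subspace is chosen, and
\[
\frac{800}r(\overline H+k)+\beta_0=O\Bigl(\frac{M^2+\sqrt B}r\Bigr).
\]
This is at most $\omega^2$ if $C$ is large and $c$ is small. Thus (P1)--(P3) hold.

\emph{Case (b).} Take $k=\lceil\sqrt r\rceil$, $\eta=1/r$ and $\ell=\lceil\log_4(2/\omega^2)\rceil=O(\log M)$. Run $P=\lceil B/b\rceil$ phases, and then continue with ordinary steps. The phases contain
\[
J_0=P(\ell+1)\le(B/b+1)(\ell+1)\le\frac n8\log(1/\eps)
\]
steps, provided that $c$ is small and $n\ge C$. In particular $P\le M$ and $B\le rM$.

Consider $\Psi_1+\Psi_2$ from Lemma~\ref{lem:stable}, where $\theta=b/(4k)=\Theta(\sqrt r)$. It increases by at most $1$ per bit, $\theta$ per step, and $\eta$ per stabilization. At every step of the real or of a silent process it is therefore at most $B+\theta J+1$. Since $J\le M^2\le\sqrt r$, we may take
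\[
\overline\Delta=O(rM),\qquad\overline H=O(M\sqrt r).
\]
With $\alpha$ as in Lemma~\ref{lem:phase},
\[
\frac{800}r(\overline H+k)+\alpha\le\frac{\omega^2}2+O\Bigl(\frac M{\sqrt r}\Bigr)\le\omega^2,
\]
because $r\ge CM^8$. Lemmas~\ref{lem:step} and~\ref{lem:phase} give (P1)--(P3).

\emph{Approximating the solution.} Embed $p_j$, $y_j$ and $e_j$ in the first block of $\R^r\times\R^r$ for even $j$, and in the second block for odd $j$. Then the vectors $p_0,\dots,p_J$ are mutually orthogonal, and $Up_{j-1}=p_j+e_j$. Let $\widetilde x=\sum_{j=0}^Jq^jp_j$. We have $\|\widetilde x\|^2\le1/(1-q^2)\le n$ and
\[
(I-qU)\widetilde x=x_0-\sum_{j=1}^Jq^je_j-q^{J+1}Up_J .
\]
Since $\|(I-qU)^{-1}\|_{\rm op}\le n$ and $q^J\le1/M$,
\[
\|x_\star-\widetilde x\|\le n\sum_{j=1}^Jq^j\|e_j\|+\eps .
\]
By (P2), the first term has expectation at most $n^2\omega\le\eps\sqrt n/100$. Also $\E\sum_j\|e_j\|^2\le J\omega^2\le10^{-4}$. Markov's inequality shows that, with probability at least $0.98$,
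\begin{equation}\label{eq:good}
\|x_\star-\widetilde x\|\le2\eps\sqrt n\qquad\text{and}\qquad\|p_j\|^2\ge\tfrac12\quad(j\le J).
\end{equation}
On this event $\|x_\star\|\le2\sqrt n$.

\emph{The output misses the tail.} Let $\mathcal I$ be the set of indices $j\in(J_0,J_0+n+2]$ whose owner is not the designated player. These indices are at most $J$, and $n/2\le|\mathcal I|\le n$. Since $q\ge e^{-2/n}$, they satisfy $q^j\ge e^{-3}\eps^{1/4}$.

For $j\in\mathcal I$, take the block of $\widehat x$ that contains $p_j$, project it onto $T_j^\perp$, and let $W_j$ be the span of the result. Then $\langle\widehat x,p_j\rangle^2\le\|\widehat x\|^2\|P_{W_j}y_j\|^2$. By (P1), $W_j$ is a function of the history and of the non-owner's matrix. Hence (P3) gives
\[
\E\sum_{j\in\mathcal I}\|P_{W_j}y_j\|^2\le n\omega^2\le10^{-4}\eps^2 .
\]
With probability at least $0.97$, both~\eqref{eq:good} holds and this sum is at most $\eps^2$. Consider this event.

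If $\|\widehat x\|>3\sqrt n$, then $\|\widehat x-x_\star\|>\sqrt n$ and we are done. Otherwise use Bessel's inequality and $\langle\widetilde x,p_j\rangle\ge q^j/2$:
\[
\|\widehat x-\widetilde x\|
\ge\Bigl(\sum_{j\in\mathcal I}\langle\widetilde x,p_j\rangle^2\Bigr)^{1/2}-\Bigl(\sum_{j\in\mathcal I}\langle\widehat x,p_j\rangle^2\Bigr)^{1/2}
\ge\Bigl(\frac{\eps^{1/4}}{60}-3\eps\Bigr)\sqrt n .
\]
By~\eqref{eq:good}, $\|\widehat x-x_\star\|\ge(\eps^{1/4}/60-5\eps)\sqrt n$. This exceeds $4\eps\sqrt n$ because $\eps\le10^{-4}$.
\end{proof}

\section{Proofs for affine VI}\label{app:affine}

\begin{proof}[Proof of Theorems~\ref{thm:bits} and~\ref{thm:rounds}]
Split the workers into two groups of sizes $m_1=\lceil m/2\rceil$ and $m_2=\lfloor m/2\rfloor$, and put $\nu_g=m/m_g\in[1,3]$. The operators of group $g$ will depend only on $Q_g$. Let $\tau=\delta/4$ and $r=\lfloor d/4\rfloor$. On unused coordinates, every local operator is $\mu$ times the identity. After translating and rescaling we may assume $z_0=0$ and $R_0=4\sqrt n$, with $n$ chosen below.

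\emph{Saddle problems.} Choose $q$ by $(1-q)^2/q=\mu^2/\tau^2$. Then $n=1/(1-q)\in[\chi/4,\chi]$. For $x,w\in\R^{2r}$, give each worker of group $g$ the saddle operator $(\nabla_x\Phi_g,-\nabla_w\Phi_g)$ of
\[
\Phi_g(x,w)=\frac\mu2\|x\|^2-\frac\mu2\|w\|^2+\tau\bigl\langle w,(I-\nu_gU_g)x-x_0\bigr\rangle-\mu n\langle x_0,x\rangle .
\]
This operator is $\mu$-strongly monotone and $(\mu+4\tau)$-Lipschitz. Its difference from the mean is $2\tau$-Lipschitz, because $\|U-\nu_gU_g\|_{\rm op}\le2$. The mean operator is
\[
F(x,w)=\bigl(\mu x+\tau(I-U)^\top w-\mu nx_0,\ \ \mu w-\tau((I-U)x-x_0)\bigr).
\]
Its root is $(x_\star,-\sqrt q\,Ux_\star)$, with $x_\star$ from~\eqref{eq:system}. Indeed, $(I-U)x_\star-x_0=-(1-q)Ux_\star$ and $\tau(1-q)=\mu\sqrt q$, so the second block vanishes. Since $(I-U)^\top U=U-I$ and $\tau\sqrt q=\mu qn$, the first block equals $\mu n[(I-qU)x_\star-x_0]=0$. The root has norm at most $\sqrt2\|x_\star\|$.

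\emph{Minimization.} Choose $q$ by $(1-q)^2/q=\mu/\tau$. Again $n\in[\chi/4,\chi]$. For $x=(u,v)$ let
\[
h_1(x)=\tfrac12\|v-Q_1u\|^2,\qquad h_2(x)=\tfrac12\|u-Q_2v\|^2+\langle U_2^\top x_0,x\rangle ,
\]
and give each worker of group $g$ the function
\[
f_g(x)=\frac\mu2\|x\|^2+\tau\nu_gh_g(x)-\frac\tau q\langle x_0,x\rangle .
\]
The Hessians of $h_1$ and $h_2$ lie between $0$ and $2I$. Hence $f_g$ is $\mu$-strongly convex and $(\mu+6\tau)$-smooth, and its Hessian differs from that of the mean by at most $4\tau$. Using $U^\top x_0=U_2^\top x_0$ and $\mu+2\tau=\tau(1+q^2)/q$, the mean gradient is
\[
\mu x+\tau(2I-U-U^\top)x+\tau U^\top x_0-\frac\tau qx_0
=\frac\tau q(I-qU)^\top\bigl[(I-qU)x-x_0\bigr].
\]
The minimizer is therefore $x_\star$.

\emph{Conclusion.} In both families the local operators are $2\delta$-Lipschitz and satisfy $\|F_i(0)\|\le2\delta\le LR_0$. Thus Assumption~\ref{ass:main} holds whenever $\|x_\star\|\le2\sqrt n$.

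Fix the randomness of the protocol and merge each group into one player. Let $\widehat x$ be the $x$-part of the output. Since $n\in[\chi/4,\chi]$, the hypotheses of Theorem~\ref{thm:rounds} imply case (a) of Proposition~\ref{prop:core}, and those of Theorem~\ref{thm:bits} imply case (b). With probability at least $0.97$, the instance is in the class and $\|\widehat z-z_\star\|>\eps R_0$. Averaging over the randomness of the protocol yields a fixed instance in the class with failure probability at least $0.97$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take $\eps=10^{-4}$ and $\chi=C_1T$ with a large constant $C_1$. Theorem~\ref{thm:rounds} applies under the first hypothesis, and Theorem~\ref{thm:bits} under the second. Suppose that $\|\widehat z-z_\star\|>\eps R_0$, and let $u$ be the point of the segment $[z_\star,\widehat z]$ at distance $\eps R_0/2$ from $z_\star$. Then
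\[
\mathrm{Gap}(\widehat z)\ge\langle F(u),\widehat z-u\rangle\ge\langle F(u),u-z_\star\rangle\ge\mu\eps^2R_0^2/4 .
\]
For minimization, $f(\widehat z)-\min f\ge\mu\eps^2R_0^2/2$. Both errors are always nonnegative, and $\mu$ equals $\delta/\chi$ or $\delta/\chi^2$, respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stream}]
Take $n=\chi/2$, $r=\lfloor d/2\rfloor$, $A=I-qU$ and $y=x_0$, with one identity row added if $d$ is odd. The singular values of $A$ lie in $[1/n,2]$, so $A^\top A$ has condition number at most $\chi^2$. The first $r$ rows depend only on $Q_2$, and the next $r$ rows only on $Q_1$.

Fix the randomness of the algorithm. By handing over the memory, two players simulate $P$ passes with $s$ bits of memory in $2P$ rounds and $2Ps$ bits. If $P\le\frac n{16}\log(1/\eps)$, then $P\le M$, and case (a) of Proposition~\ref{prop:core} applies. The relative error then exceeds $\eps$ with probability at least $0.97$, which contradicts the assumed guarantee.
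\end{proof}

\section{Upper bounds for nonlinear VI}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{One exact iteration.} Let $G=F-F_1$ and $\gamma=1/(2\delta)$. Worker 1 runs the splitting method of \citet{tseng2000}:
\[
y=(I+\gamma F_1)^{-1}\bigl(z-\gamma G(z)\bigr),\qquad z^+=y-\gamma\bigl(G(y)-G(z)\bigr).
\]
It evaluates the resolvent of $F_1$ locally. We have $z^+=z-\gamma F(y)$ and $\|z^+-y\|\le\frac12\|z-y\|$. Hence
\begin{align*}
\|z^+-z_\star\|^2&=\|z-z_\star\|^2-2\gamma\langle F(y),y-z_\star\rangle+\|z^+-y\|^2-\|z-y\|^2\\
&\le\|z-z_\star\|^2-\frac\mu\delta\|y-z_\star\|^2-\frac34\|z-y\|^2
\le\Bigl(1-\frac{3\mu}{8\delta}\Bigr)\|z-z_\star\|^2 .
\end{align*}

\emph{Rounding.} The resolvent is nonexpansive, so errors of size $\xi$ in the two values of $G$ move $z^+$ by at most $2\xi/\delta$. With $\xi=c\mu\eps R_0$, accuracy $\eps R_0$ is reached after $O((\delta/\mu)\log(1/\eps))$ iterations. All points stay within $O(R_0)$ of $z_0$, where the local operators have norm $O(LR_0)$.

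To evaluate $G$ at a point, worker 1 broadcasts a net point $\widetilde z$ within distance $\xi/(2\delta)$ of it. Every other worker replies with a net point within $\xi/2$ of $F_i(\widetilde z)$. A ball of radius $\rho$ has a $t$-net of size $(1+2\rho/t)^d$. One evaluation thus takes two rounds and $O(md\Lambda)$ bits, which proves (i).

\emph{Minimization.} Let $f=\frac1m\sum_if_i$ and $\phi(z)=\min_y\{f(y)+\frac\delta2\|y-z\|^2\}$. This function is $\delta$-smooth and $\mu'$-strongly convex with $\mu'=\mu/2$, and its minimizer is $z_\star$. Its gradient is $\delta(z-y(z))$, where $y(z)$ is the root of $F+\delta(\cdot-z)$.

The shifted operator is $\delta$-strongly monotone. Adding the shift to $F_1$ leaves $G$ unchanged. The method above therefore finds $y(z)$ to accuracy $R_0e^{-O(\Lambda)}$ in $O(\Lambda)$ rounds of $O(md\Lambda)$ bits, whenever $\|z-z_0\|\le R_0e^{O(\Lambda)}$.

Worker 1 applies the accelerated gradient method to $\phi$ \citep[Section~2.2]{nesterov2018}. An exact iteration on its two variables $(x,v)$ multiplies
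\[
\mathcal V=\phi(x)-\min\phi+\frac{\mu'}2\|v-z_\star\|^2
\]
by at most $1-\sqrt{\mu'/\delta}$. The gradient enters the new $x$ and $v$ with coefficients $1/\delta$ and $1/\sqrt{\mu'\delta}$. The function $\sqrt{\phi-\min\phi}$ is $\sqrt{\delta/2}$-Lipschitz, so a gradient error $\xi'$ changes $\sqrt{\mathcal V}$ by $O(\xi'/\sqrt\mu)$. With $\xi'=c\mu\eps R_0/\chi$, the iterates stay within $O(\chi R_0)$ of $z_0$, and $O(\chi\Lambda)$ iterations give $\|v-z_\star\|\le\eps R_0$. This proves (ii).
\end{proof}

\end{document}
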